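\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\KF}{K_{\mathcal{F}}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\ulim}{\operatorname{lim\,sup}^{*}}
\newcommand{\llim}{\operatorname{lim\,inf}_{*}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Holonomy tubes and leafwise K\"ahler--Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
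\maketitle

\begin{abstract}
Brunella proved that the Poincar\'e metrics on the leaves of a holomorphic foliation by curves vary plurisubharmonically. We extend this theorem to foliations of arbitrary rank on projective and Stein manifolds, with the K\"ahler--Einstein volume form in place of the Poincar\'e metric. The two facts which underlie the theory in rank one, the absence of vanishing cycles and the pseudoconvexity of covering tubes, both fail in rank two. We work instead with the envelope of holomorphy of a holonomy tube. This gives the plurisubharmonic variation of leafwise Bergman kernels, from which we recover the K\"ahler--Einstein volume form by a fixed point construction.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Our subject is the way in which canonical metrics on the leaves of a holomorphic foliation $\F$ depend on the leaf. In the simplest case the leaves are Riemann surfaces, and the canonical metric is the Poincar\'e metric $e^{\phi}|dz|^2$, where
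\[
\frac{\partial^2\phi}{\partial z\,\partial\bar z}=e^{\phi}.
\]
This equation only involves derivatives along the leaves. Nevertheless, $\phi$ is plurisubharmonic in all variables. On Stein manifolds this comes from the work of Ilyashenko \cite{Il1,Il2}, Suzuki \cite{Su} and Yamaguchi \cite{Ya}. On compact K\"ahler manifolds it is a theorem of Brunella \cite{Br1,Br2}. It equips the canonical bundle $\KF$ with a natural positively curved metric, and it shows that a single hyperbolic leaf forces almost all leaves to be hyperbolic.

For leaves of higher dimension, the corresponding equation is the K\"ahler--Einstein equation $\det(\phi_{j\bar k})=e^\phi$. Plurisubharmonic variation is known for leaves which are the fibres of a map: see Schumacher \cite{Sc} and Tsuji \cite{Ts} for canonically polarized manifolds, and Choi \cite{Ch} for strongly pseudoconvex domains. The analogous results for Bergman kernels are due to Berndtsson \cite{Be} and Berndtsson--P\u aun \cite{BP}. For general foliations on projective manifolds, Campana and P\u aun \cite{CP} proved that $\KF$ is pseudoeffective unless $\F$ is uniruled, but their method does not involve metrics on the leaves. To our knowledge, the analogue of Brunella's theorem in higher rank has remained open, even for regular foliations on projective manifolds. In this paper we prove it.

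Every complex manifold $L$ carries a largest subsolution $\kappa_L$ of the K\"ahler--Einstein equation, possibly equal to $-\infty$. If $L$ has a complete K\"ahler--Einstein metric of Ricci curvature $-1$, then $e^{\kappa_L}$ is its volume form. Let $\F$ be a foliation of any rank on a projective or Stein manifold $X$. Theorems \ref{main} and \ref{auto} show the following.
\begin{itemize}
\item If $\F$ is regular, then the $\kappa_L$ fit together into a plurisubharmonic metric on $\KF$.
\item If $\F$ is singular, and either $X$ is Stein or $\KF$ is nef, then there is a plurisubharmonic metric on $\KF$ which equals $\kappa_L$ on almost every leaf. It does so on every leaf if $T_\F$ is locally free.
\item For an arbitrary $\F$, we obtain a plurisubharmonic metric by taking on each leaf the largest subsolution which satisfies a growth condition.
\end{itemize}
Some correction is needed in the last case already in rank one (Remark \ref{blowup}). We do not prove that it leaves almost every leaf unchanged when $\F$ is singular and $\KF$ is not nef. We also do not treat compact K\"ahler manifolds which are not projective.

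We now outline the proof and compare it with the existing approach. In rank one, the universal covers of the leaves through a transversal form a Hausdorff manifold with good convexity properties. In Section \ref{tubes} we give examples showing that both Hausdorffness and convexity fail in rank two. We therefore use holonomy covers, which always form a Hausdorff manifold, and pass to its envelope of holomorphy. The holonomy covers survive in the envelope as connected components of the smooth parts of the fibres. Since Bergman kernels are computed one component at a time, this is enough to prove in Theorem \ref{bergman} that leafwise Bergman kernels vary plurisubharmonically, for all singular foliations on $X$.

In Sections \ref{local} and \ref{global} we pass from Bergman kernels to the K\"ahler--Einstein equation. The idea of proving positivity by iterating Bergman kernels is due to Tsuji \cite{Ts}, and our fixed points are versions of canonically balanced metrics \cite{Do,BBGZ}. Our leaves may be dense and have infinite volume, so the convergence theorems for compact manifolds do not apply. We add an obstacle to the iteration, which controls the ends of the leaves. We then identify the limit using the viscosity formulation of \cite{EGZ} and the method of relaxed limits of Barles and Souganidis \cite{BS}.

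\section{Foliations and holonomy tubes}\label{tubes}

Throughout, $X$ is a connected complex manifold of dimension $p+q$ which is either projective or Stein. A foliation $\F$ of rank $p\geq 1$ is a saturated involutive subsheaf $T_\F\subset T_X$ of rank $p$. It is a subbundle outside of an analytic set $\Sigma$ of codimension at least two, and it is \emph{regular} if $\Sigma=\emptyset$. Leaves are taken in $X\setminus\Sigma$, and $\KF=(\det T_\F)^*$. A property holds for \emph{almost every leaf} if the union of the other leaves has measure zero.

A \emph{flow box} is a chart $(z,t)\in B\times T$ in $X\setminus\Sigma$ whose plaques are the level sets of $t$. Here $B\subset\C^p$ is the unit ball and $T\subset \C^q$ is a ball. We assume that the coordinates, and trivializations of the line bundles in use, extend to a neighbourhood of the compact closure of the box.

The classical theory glues together the universal covers of the leaves through the transversal $\{0\}\times T$. The result is Hausdorff only in the absence of \emph{vanishing cycles}: loops which are essential in their leaf, but which are limits of loops that are contractible in nearby leaves. Regular foliations by curves on compact K\"ahler manifolds have no vanishing cycles \cite{Br2}. The following variant of the turbulent foliations of \cite{Gh} shows that this is special to rank one.

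\begin{example}
Let $f:Y\to\mathbb{P}^1$ be the elliptic surface defined by a general pencil of plane cubics, with $D=f^{-1}(\infty)$ smooth. Let $C=\C/\Lambda$ be an elliptic curve with coordinate $w$. The equation $dw=df$ defines a regular foliation on $Y\times C$, since near $D\times C$ it reads $s^2dw+ds=0$, with $s=1/f$. The leaves are $D\times C$ and the graphs $w=f+c$, which are copies of $Y\setminus D$.

Choose a Lefschetz thimble over a path from a nodal fibre to $D$. It gives a continuous family of loops $\gamma_s$ in the fibres of $f$, where $\gamma_0$ is essential in $D$, and $\gamma_s$ is contractible in $Y\setminus D$ for $s\neq0$. Each loop $\gamma_s\times\{0\}$ lies in a leaf. Hence $\gamma_0\times\{0\}$ is a vanishing cycle.
\end{example}

We will therefore use the holonomy cover $\widetilde L$ of a leaf $L$. This is the normal cover defined by the kernel of the holonomy representation. Given a flow box, take the germs of the first integral $t$ at the points of $\{0\}\times T$, and continue them along all leafwise paths. The germs obtained in this way form a connected open subset $U$ of the \'etal\'e space of $\mathcal{O}_X^q$, which is Hausdorff by the identity theorem. We call $U$ the \emph{holonomy tube}. It consists of the arrows of the holonomy groupoid with source in $\{0\}\times T$. It carries a local biholomorphism $e:U\to X$ and a submersion $\pi:U\to T$, given by the base point and the value of a germ. The fibre $U_t=\pi^{-1}(t)$ is the holonomy cover of the leaf through $(0,t)$, and the germs of $t$ define a lift of the flow box to $U$.

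For foliations by curves on Stein manifolds, the covering tubes are Stein \cite{Il2}. This also fails in rank two.

\begin{example}
Let $X=\{x(x-1)=au+bv\}\subset\C^5$, foliated by the submersion $(a,b)$. The fibres are isomorphic to $\C^2$, except for the fibre over the origin, which consists of two planes. In particular, all leaves are simply connected. For the transversal $x=u=v=0$, the tube is the preimage of $T$ in $X$ with the plane $\{x=1,\ a=b=0\}$ removed. This plane has codimension two, so the tube is not Stein.
\end{example}

In this example the tube becomes Stein after we add a new component to one fibre. Something similar is true in general.

\begin{proposition}\label{envelope}
Suppose that $X$ is Stein. Then $U$ is an open subset of a connected Stein manifold $W$, to which $e$ and $\pi$ extend as a local biholomorphism $e:W\to X$ and a holomorphic map $\pi:W\to\C^q$. Let $W^\circ\subset W$ be the set where $\pi$ is a submersion. Then for every $t\in T$, the cover $U_t$ is a connected component of $W^\circ\cap\pi^{-1}(t)$.
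\end{proposition}

\begin{proof}
A connected unramified domain over a Stein manifold has a Stein envelope of holomorphy \cite{DG,Ro}. This is a connected Stein manifold $W$, with a local biholomorphism to $X$ and a map $j:U\to W$ over $X$, such that $j^*:\mathcal{O}(W)\to\mathcal{O}(U)$ is bijective. In particular $\pi$ extends to $W$. The germ of the extension at $j(u)$, viewed as a germ on $X$, is $u$ itself. Hence $j$ is injective.

By the identity theorem, $d\pi$ annihilates $e^*T_\F$. Since $T_\F$ is saturated, we have $e^*T_\F=\ker d\pi$ on $W^\circ$, and $e(W^\circ)$ avoids $\Sigma$. Let $C$ be the component of $W^\circ\cap\pi^{-1}(t)$ which contains $U_t$. It is a connected integral manifold, so $e$ maps it locally biholomorphically to the leaf $L$ through $(0,t)$. Take a path in $C$ starting in $U_t$. Its image in $L$ lifts to the covering space $U_t$, and lifts to the Hausdorff manifold $C$ are unique. So the path remains in $U_t$, and $C=U_t$.
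\end{proof}

\begin{remark}\label{hyperplane}
If $X$ is projective and $H$ is a hyperplane section, then $X\setminus H$ is Stein. For a leaf $L\not\subset H$, the set $L\setminus H$ is a leaf in $X\setminus H$, and $\pi_1(L\setminus H)\to\pi_1(L)$ is surjective. Hence the holonomy cover of $L\setminus H$ is the complement in $\widetilde L$ of the preimage of $H$.
\end{remark}

\begin{corollary}\label{zariski}
Every holonomy cover $\widetilde L$ becomes Stein after removing a proper analytic subset.
\end{corollary}

\begin{proof}
We may assume that $X$ is Stein and that $\widetilde L=U_t$. Choose $g\in\mathcal{O}(W)$ which vanishes on $W\setminus W^\circ$ but not identically on $U_t$. Then $U_t\setminus\{g=0\}$ is a closed submanifold of the Stein manifold $W\setminus\{g=0\}$.
\end{proof}

\section{Background on $L^2$ methods}

We use additive notation for line bundles and $\mathbb{Q}$-line bundles. A \emph{metric} is a collection of local weights $\psi$ with values in $[-\infty,\infty)$, the squared norm of a section $s$ being $|s|^2e^{-\psi}$. It is \emph{psh} if the weights are plurisubharmonic, where we allow the constant $-\infty$. In a flow box we trivialize $\KF$ by $dz_1\wedge\dots\wedge dz_p$. A metric $\phi$ on $\KF$ is then the same as a leafwise volume form $e^\phi d\lambda(z)$, where $\lambda$ is Lebesgue measure. For a section $f$ of $K_Y+E$ over a manifold $Y$, and a metric $\psi$ on $E$, we write $\|f\|^2_\psi=\int_Y|f|^2e^{-\psi}d\lambda$.

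We freely use two extension theorems. Psh functions extend across analytic sets of codimension at least two, and square integrable holomorphic functions extend across proper analytic sets. We also need the following three results.

\begin{theorem}[$L^2$ extension \cite{OT,Bl,GZ}]\label{ot}\leavevmode
\begin{enumerate}
\item Let $Y\to\{|\tau|<r\}$ be a submersion from a Stein manifold, and let $\psi$ be a psh metric on a line bundle $E$. Every holomorphic section $f$ of $K_{Y_0}+E$ of finite norm extends to a holomorphic family of sections $f_\tau$ of $K_{Y_\tau}+E$, such that the average of $\|f_\tau\|^2_\psi$ over the disc is at most $\|f\|_\psi^2$.
\item Let $\psi$ be psh on $B$, with $\psi(x)>-\infty$. There is $f\in\mathcal{O}(B)$ with $f(x)=1$ and $\|f\|_\psi^2\le C_pe^{-\psi(x)}$.
\end{enumerate}
\end{theorem}

\begin{theorem}[H\"ormander's estimate \cite{D1}]\label{hormander}
Let $(Y,\omega)$ be a K\"ahler manifold of dimension $p$ which is Stein outside of a proper analytic subset, and let $\psi\not\equiv-\infty$ be a psh metric on a line bundle $E$ with $\ddb\psi\ge\omega$. For every smooth compactly supported section $s$ of $K_Y+E$, there is a holomorphic section $g$ with
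\[
\|g-s\|_\psi^2\le C_p\int_Y|\bar\partial s|_\omega^2\,e^{-\psi}\,\omega^p.
\]
\end{theorem}

Here one solves the $\bar\partial$-equation on the Stein part and then extends $g$. By Corollary \ref{zariski}, the theorem applies to all holonomy covers.

When $X$ is projective, we fix an ample line bundle $A$ with a smooth metric $a$ of positive curvature.

\begin{theorem}[Demailly approximation \cite{D2}]\label{approx}
Let $X$ be projective, let $h_1\not\equiv-\infty$ be a psh metric on a $\mathbb{Q}$-line bundle $E$, and let $\delta>0$ be rational. There is a psh metric $h\ge h_1+\delta a$ on $E+\delta A$ with $\ddb h\ge\frac\delta2\ddb a$, such that $\{h=-\infty\}$ is analytic and $h$ is smooth on its complement.
\end{theorem}

\section{Leafwise Bergman kernels}

Let $\psi$ be a metric on a line bundle $E$ which is psh along a leaf $L$. For $x\in L$, choose a lift $\tilde x\in\widetilde L$ and define
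\[
b(\psi)(x)=\sup\big\{\log|f(\tilde x)|^2\ :\ f\in H^0(\widetilde L,K_{\widetilde L}+E),\ \|f\|_\psi\le1\big\}.
\]
This is independent of the lift because the cover is normal. It defines a metric on $\KF+E$ along $L$. The operator $b$ preserves order, and $b(\psi+c)=b(\psi)+c$ for constants $c$.

\begin{theorem}\label{bergman}
Let $\F$ be a foliation of any rank on a projective or Stein manifold $X$. If $\psi$ is a psh metric on a line bundle $E$ over $X$, then $b(\psi)$ is psh on $X\setminus\Sigma$. It therefore extends to a psh metric on $\KF+E$ over $X$.
\end{theorem}

\begin{proof}
The statement is local near a point $x\notin\Sigma$. Removing a proper analytic subset from a manifold does not change its Bergman kernel. So by Remark \ref{hyperplane} we may assume that $X$ is Stein.

Choose a flow box around $x$, and view it as a subset of the manifold $W$ of Proposition \ref{envelope}. Choose $g\in\mathcal{O}(W)$ vanishing on $W\setminus W^\circ$, with $g(x)\neq0$. Then $Y=W\setminus\{g=0\}$ is Stein and $\pi$ is a submersion on $Y$. The Bergman kernel at a point only depends on the connected component of that point. Hence, near $x$, the metric $b(\psi)$ is the logarithm $\beta$ of the Bergman kernel of the fibres of $\pi|_Y$. It remains to see that $\beta$ is psh. This is Berndtsson's theorem \cite{Be} in the setting of Stein manifolds, and we recall the proof from \cite{GZ}.

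First, $\beta$ is upper semicontinuous. Indeed, let $y_j\to y$ and let $f_j$ be sections of norm at most $1$ on the fibres through $y_j$. Since $\psi$ is locally bounded above, a subsequence converges locally uniformly, in product charts, to a section on the fibre through $y$. The limit has norm at most $1$, by Fatou's lemma and the upper semicontinuity of $\psi$.

Next, let $\sigma$ be a small holomorphic disc in $Y$ with $\beta(\sigma(0))>-\infty$. The pullback of $Y$ along $\pi\circ\sigma$ is a Stein manifold which submerses to the disc. Take a section $f$ of norm $1$ which realizes $\beta(\sigma(0))$, and extend it by Theorem \ref{ot}. For almost every $\tau$ we have
\[
\log|f_\tau(\sigma(\tau))|^2\le\beta(\sigma(\tau))+\log\|f_\tau\|_\psi^2 .
\]
The left side is subharmonic and equals $\beta(\sigma(0))$ at the origin. The last term has non-positive average, by Jensen's inequality. So $\beta\circ\sigma$ satisfies the sub-mean value inequality.
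\end{proof}

\section{K\"ahler--Einstein volume forms: Local theory}\label{local}

For a smooth function $f$ on an open subset of $\C^p$, write $\MA(f)=\det(\partial^2f/\partial z_j\partial\bar z_k)$.

\begin{definition}
Let $L$ be a connected complex manifold of dimension $p$, and let $\psi$ be a smooth metric on a $\mathbb{Q}$-line bundle $E$. A psh metric $\phi$ on $K_L+E$ is a \emph{$\psi$-subsolution} if
\begin{equation}\label{sub}
\MA(f)(x)\ge e^{\phi(x)-\psi(x)}
\end{equation}
whenever $f$ is smooth and $\phi-f$ has a finite local maximum at $x$. When $E$ is trivial and $\psi=0$, we simply say \emph{subsolution}.
\end{definition}

Note that the Levi form of such an $f$ is semipositive at $x$, because $\phi$ is psh. Subsolutions pull back, as volume forms, under holomorphic maps between manifolds of the same dimension: the pullback is $-\infty$ at the critical points, so there is nothing to check there.

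If $\phi$ is a $\psi$-subsolution near $\overline B$, then testing against $f=-(p+1)\log(1-|z|^2)$ gives the Schwarz lemma
\begin{equation}\label{schwarz}
\phi\le-(p+1)\log(1-|z|^2)+p\log(p+1)+\sup\nolimits_B\psi .
\end{equation}

For a sequence of functions $u_j$, let $\ulim u_j(x)$ be the largest value of $\limsup u_j(x_j)$ over all sequences $x_j\to x$, and define $\llim u_j$ symmetrically. Thus $\ulim u_j=\inf_k(\sup_{j\ge k}u_j)^*$, where $*$ denotes upper semicontinuous regularization. It is psh if the $u_j$ are psh and locally uniformly bounded above.

\begin{lemma}\label{points}
Let $u_j$ be functions on $\{|z|\le r\}\times T$ which are uniformly bounded above, and let $u=\ulim u_j$. Let $f(z)$ be continuous, and suppose that $u(\cdot,0)-f$ has a finite strict maximum at $z=0$. Then, along a subsequence, there are points $x_j=(z_j,t_j)\to0$ such that $u_j(x_j)\to u(0)$ and
\[
u_j(z,t_j)-f(z)\le u_j(x_j)-f(z_j)+j^{-2}\qquad(|z|\le r).
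\]
The term $j^{-2}$ can be omitted if the $u_j$ are upper semicontinuous on plaques.
\end{lemma}

\begin{proof}
Choose a subsequence and points $(z_j',t_j)\to0$ at which the values of $u_j$ tend to $u(0)$. Let $z_j$ maximize $u_j(\cdot,t_j)-f$ up to the allowed error. Then $\liminf(u_j(x_j)-f(z_j))\ge u(0)-f(0)$. Any limit point $z$ of the $z_j$ therefore satisfies $u(z,0)-f(z)\ge u(0)-f(0)$, so $z=0$. It follows that $u_j(x_j)\to u(0)$.
\end{proof}

\begin{lemma}\label{stable}
Let $u_j$ be functions on a flow box which are $\psi_j$-subsolutions on every plaque, where $\psi_j\to\psi$ uniformly. Then $u=\ulim u_j$ is a $\psi$-subsolution on every plaque. The same holds if the $u_j$ are locally uniformly bounded above, psh on plaques, and only satisfy \eqref{sub} at points where $u_j>-C_j$, for constants $C_j\to\infty$.
\end{lemma}

\begin{proof}
In the first case, local upper bounds come from \eqref{schwarz}. The function $u(\cdot,0)$ is psh, being the decreasing limit in $k$ of $(\sup_{j\ge k,\,|t|<1/k}u_j(\cdot,t))^*$. Suppose that $u(\cdot,0)-f$ has a finite local maximum at $0$. Adding $|z|^4$ to $f$ makes the maximum strict. Now apply \eqref{sub} at the points $x_j$ of Lemma \ref{points} and pass to the limit.
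\end{proof}

By Choquet's lemma, it follows that the regularized supremum of any family of upper semicontinuous leafwise subsolutions is a leafwise subsolution. In particular, every manifold $L$ has a largest subsolution $\kappa_L$. We call $e^{\kappa_L}$ the \emph{K\"ahler--Einstein volume form} of $L$. It is invariant under automorphisms, and hence compatible with normal covers. The name is justified by the following version of Yau's Schwarz lemma \cite{Yau}.

\begin{lemma}\label{complete}
If $g$ is a complete K\"ahler metric on $L$ with $\operatorname{Ric}(g)=-g$, then $\kappa_L=\log\det(g_{j\bar k})$.
\end{lemma}

\begin{proof}
The metric $\phi_0=\log\det(g_{j\bar k})$ has Levi form $g$, so it is a subsolution. Let $\phi$ be another one, put $v=\phi-\phi_0$, and fix a point $o$ where $v$ is finite. Let $r$ be the distance from $o$, and put $D=1-r^2/R^2$ for $R\ge1$. The function $v+2p\log D$ attains its maximum over $\{r<R\}$ at some point $x$.

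By Laplacian comparison, $\Delta r^2\le C(1+r)$, where $\Delta=g^{j\bar k}\partial_j\partial_{\bar k}$. As usual, if $x$ lies in the cut locus we replace $r$ by a smooth upper support function. Inequality \eqref{sub} and the inequality of arithmetic and geometric means give, at $x$,
\[
p\,(e^{v/p}-1)\le\Delta(-2p\log D)\le\frac{C}{RD^2}.
\]
Hence $e^{v(o)/p}\le D(x)^2e^{v(x)/p}\le1+C/R$. Letting $R\to\infty$ gives $v(o)\le0$.
\end{proof}

The last local fact that we need is a standard smoothing procedure (compare \cite{EGZ}).

\begin{lemma}\label{smooth}
Let $\phi\not\equiv-\infty$ be a subsolution near $\overline B$. Then there are smooth psh functions $f_j\ge\phi$ near $\{|z|\le\frac12\}$ such that $\MA(f_j)\ge e^{f_j}$ and $\ulim f_j=\phi$.
\end{lemma}

\begin{proof}
For $|z|<\frac34$ put $\phi_\delta(z)=\max_{|y|\le1}(\phi(y)-|z-y|^2/\delta)$. This function is semiconvex and at least $\phi$. The averages of $\phi$ over balls of a small fixed radius $s$ are bounded below, so any maximizer $y$ satisfies $|y-z|^2\le s^2+C_s\delta$. Thus $y-z\to0$ uniformly as $\delta\to0$. Consequently $\ulim\phi_\delta=\phi$, and for small $\delta$ we have
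\[
\phi_\delta=\max_{|v|\le1/8}\big(\phi(\cdot+v)-|v|^2/\delta\big).
\]
This is an attained supremum of subsolutions, and it is continuous, so it is a subsolution.

By Alexandrov's theorem, $\phi_\delta$ has a second order Taylor expansion almost everywhere. There \eqref{sub} gives $\MA(\phi_\delta)\ge e^{\phi_\delta}$. The distributional Levi form dominates the pointwise one. Let $f=\phi_\delta*\eta$, for a radial mollifier $\eta$. The concavity of $\det^{1/p}$ and the convexity of the exponential give
\[
\MA(f)^{1/p}\ge e^{\phi_\delta/p}*\eta\ge e^{f/p}.
\]
Finally, $\phi_\delta\le f\le\phi_\delta+\delta$ when the support of $\eta$ is small.
\end{proof}

\section{K\"ahler--Einstein volume forms: Global theory}\label{global}

\subsection{Balanced metrics with an obstacle}

In this section we construct psh metrics which dominate leafwise subsolutions. We fix the following data:
\begin{itemize}
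\item a $\mathbb{Q}$-line bundle $E$ on $X$ with a smooth psh metric $\psi$;
\item a proper analytic subset $Z\subset X$ containing $\Sigma$;
\item a psh metric $h$ on $\KF+E$, smooth on $X\setminus Z$, with $\ddb h\ge\omega$ for some K\"ahler form $\omega$.
\end{itemize}

\begin{proposition}\label{key}
There is a psh metric $u$ on $\KF+E$ which is a $\psi$-subsolution on every leaf and has the following property. Let $w$ be an upper semicontinuous leafwise subsolution on $X\setminus Z$, and let $\chi\le\psi$ be a smooth strictly psh metric on $E|_{X\setminus Z}$. If the sets $\{w+\chi-h\ge-C\}$ are compact in $X\setminus Z$ for all $C$, then $w+\chi\le u$ on $X\setminus Z$.
\end{proposition}

\begin{proof}
Fix $N\ge0$. Let $m$ range over the positive integers for which $(m+1)E$ is a line bundle. For a psh metric $\phi$ on $\KF+E$, define
\[
S_m\phi=\frac{1}{m+1}\Big(b(m\phi+\psi)-p\log\frac m\pi\Big),\qquad R_m\phi=\max(h-N,\,S_m\phi).
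\]
By Theorem \ref{bergman}, these are again psh metrics on $\KF+E$. Both operators preserve order. All inequalities below are taken on $X\setminus\Sigma$.

\medskip\noindent\emph{Step 1: a fixed point.}
Cover $X\setminus\Sigma$ by flow boxes $V_i$. On $V_i$ put $\beta_i=C_i-(p+1)\log(1-|z|^2)$, where
\[
C_i\ge\sup\nolimits_{V_i}h,\qquad C_i\ge p\log(2p+1)+\sup\nolimits_{V_i}\psi .
\]
The Bergman kernel of $B$ for the measure $(1-|z|^2)^\alpha d\lambda$ is
\[
\pi^{-p}(\alpha+1)\cdots(\alpha+p)\,(1-|z|^2)^{-\alpha-p-1}.
\]
Take $\alpha=m(p+1)$, so that $\alpha+p\le m(2p+1)$. The kernel of a holonomy cover is at most the kernel of a plaque. It follows that $\phi\le\beta_i$ implies $R_m\phi\le\beta_i$.

Let $\mathcal{P}$ be the set of psh metrics $\phi$ with $\phi\le R_m\phi$ and $\phi\le\beta_i$ for all $i$. It contains $h-N$ and is preserved by $R_m$. Let $\phi_m=(\sup\mathcal{P})^*$. Every $\phi\in\mathcal{P}$ satisfies $\phi\le R_m\phi\le R_m\phi_m$, and $R_m\phi_m$ is upper semicontinuous. So $\phi_m\in\mathcal{P}$. Then $R_m\phi_m\in\mathcal{P}$ as well, and hence
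\begin{equation}\label{fixed}
\phi_m=\max(h-N,\,S_m\phi_m).
\end{equation}
Put $\overline u=\ulim\phi_m$ and $\underline u=\llim\phi_m$. Then $\overline u$ is psh and $\underline u\le\overline u\le\beta_i$. On $X\setminus Z$ we also have $\underline u\ge h-N$.

\medskip\noindent\emph{Step 2: $\overline u$ satisfies \eqref{sub} along the leaves at all points where $\overline u>h-N$.}
Centre a flow box at such a point, and suppose that $\overline u(\cdot,0)-f$ has a local maximum at $0$. Let $H$ be a Hermitian form strictly larger than the Levi form of $f$ at $0$. By Taylor's formula there is a holomorphic polynomial $P$ such that $\overline u(\cdot,0)-2\Re P-H$ has a strict maximum at $0$ over a small ball $\{|z|\le r\}$.

Along a subsequence, Lemma \ref{points} gives points $x_m=(z_m,t_m)\to0$ with $c_m:=\phi_m(x_m)\to\overline u(0)$ and
\[
\phi_m(z,t_m)\le c_m+2\Re P_m(z)+H(z-z_m)\qquad(|z|\le r).
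\]
Here we have expanded $2\Re P+H$ around $z_m$. The $P_m$ are holomorphic polynomials, uniformly bounded on the ball, with $P_m(z_m)=0$.

Let $g$ be a holomorphic section on the holonomy cover through $x_m$. Apply the mean value inequality to $|ge^{-mP_m}|^2$ on the ellipsoids $H(z-z_m)=\mathrm{const}<m^{-1/2}$. Since $\int_{\C^p}e^{-mH}d\lambda=(\pi/m)^p/\det H$, we get
\[
\|g\|^2_{m\phi_m+\psi}\ge(1-o(1))\,|g(x_m)|^2\,e^{-mc_m-\psi(0)}\,\frac{(\pi/m)^p}{\det H},
\]
where the term $o(1)$ is independent of $g$. Therefore
\[
(m+1)S_m\phi_m(x_m)\le mc_m+\psi(0)+\log\det H+o(1).
\]
As $h$ is upper semicontinuous, $c_m>h(x_m)-N$ for large $m$. So $S_m\phi_m(x_m)=c_m$ by \eqref{fixed}. In the limit we obtain $\overline u(0)\le\psi(0)+\log\det H$. Now let $H$ decrease to the Levi form of $f$.

\medskip\noindent\emph{Step 3: if $f$ is smooth and strictly psh on a plaque, and $\underline u-f$ has a local minimum on that plaque at $x\notin Z$, then $\MA(f)(x)\le e^{\underline u(x)-\psi(x)}$.}
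Centre a flow box in $X\setminus Z$ at $x$. Let $H$ be a positive definite Hermitian form strictly smaller than the Levi form of $f$ at $0$. Argue as in Step 2, applying Lemma \ref{points} to $-\phi_m$. We obtain $r<\frac12$ and points $x_m=(z_m,t_m)\to0$ with $c_m:=\phi_m(x_m)\to\underline u(0)$ and
\begin{equation}\label{below}
\phi_m(z,t_m)\ge c_m-m^{-2}+2\Re P_m(z)+H(z-z_m)\qquad(|z|\le r).
\end{equation}

Let $0\le\theta\le1$ be a cutoff function supported in $\{|z|<r\}$ and equal to $1$ on $\{|z|\le r/2\}$. Lift the plaque through $x_m$ to the holonomy cover $\widetilde L$. On this lift put $s=\theta e^{mP_m}$, and extend $s$ by zero to a section of $(m+1)(\KF+E)$ over $\widetilde L$. By \eqref{below},
\begin{equation}\label{peak}
\|s\|^2_{m\phi_m+\psi}\le(1+o(1))\,e^{-mc_m-\psi(0)}\,\frac{(\pi/m)^p}{\det H}.
\end{equation}
To make $s$ holomorphic, consider the metric on $\widetilde L$ given by
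\[
\Psi=(m-k)\phi_m+k(h-N)+\psi+p\,\theta\log|z-z_m|^2 .
\]
Since $z_m\to0$, the curvature of the last term is at least $-C\omega$, with $C$ independent of $m$. We can therefore fix $k$ such that $\ddb\Psi\ge\omega$ for all large $m$. By \eqref{fixed} we have $\Psi\le m\phi_m+\psi$.

The form $\bar\partial s$ is supported in $\{r/2\le|z|\le r\}$. There $h$, $\psi$, $P_m$ and $\log|z-z_m|$ are uniformly bounded, and $H(z-z_m)\ge\delta>0$. So \eqref{below} and Theorem \ref{hormander} give a holomorphic section $g$ on $\widetilde L$ with
\[
\|g-s\|^2_{m\phi_m+\psi}\le\|g-s\|_\Psi^2\le Ce^{-mc_m-m\delta}.
\]
The weight $e^{-\Psi}$ is not integrable near $x_m$, so $g(x_m)=s(x_m)=1$. The correction is exponentially smaller than the right side of \eqref{peak}, so $g$ also satisfies \eqref{peak}. Using \eqref{fixed}, we conclude that
\[
(m+1)c_m\ge(m+1)S_m\phi_m(x_m)\ge mc_m+\psi(0)+\log\det H-o(1).
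\]
Thus $\underline u(0)\ge\psi(0)+\log\det H$. Now let $H$ increase to the Levi form of $f$.

\medskip\noindent\emph{Step 4: $w+\chi\le\underline u$ on $X\setminus Z$.}
Suppose not. The function $w+\chi-\underline u$ is upper semicontinuous and at most $w+\chi-h+N$. So it attains a maximum $M>0$. Centre a flow box in $X\setminus Z$ at a maximum point, and restrict to the central plaque.

Let $f_j$ approximate $w$ as in Lemma \ref{smooth}. Choose $c>0$ such that $\chi-c|z|^2$ is strictly psh, and put $F_j=f_j+\chi-c|z|^2$. Since $\chi\le\psi$, we have
\[
\MA(F_j)\ge\MA(f_j)\ge e^{f_j}\ge e^{F_j-\psi}.
\]
Let $y_j$ maximize $F_j-\underline u$ over $\{|z|\le\frac12\}$. The maximum is at least $M$. Any limit point $y$ of the $y_j$ satisfies $(w+\chi-\underline u)(y)-c|y|^2\ge M$, and so $y=0$. Hence $y_j$ is an interior point for large $j$. Step 3 then gives $\MA(F_j)\le e^{\underline u-\psi}$ at $y_j$. So $F_j(y_j)\le\underline u(y_j)$, which contradicts $M>0$.

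\medskip\noindent\emph{Step 5: removing the obstacle.}
Write $\overline u_N$ for the metric $\overline u$ obtained from $N$, and put $u=\ulim\overline u_N$ as $N\to\infty$. The bounds $\beta_i$ are independent of $N$, so $u$ is psh. It is a leafwise $\psi$-subsolution by Step 2 and the second part of Lemma \ref{stable}. It dominates $w+\chi$ by Step 4.
\end{proof}

\subsection{Plurisubharmonic variation}

\begin{definition}
Let $\phi$ be a subsolution on a leaf $L$.
\begin{enumerate}
\item If $X$ is Stein, $\phi$ is \emph{admissible} if, relative to a smooth metric on $\KF$ over $X$, it is bounded above on $L\cap K$ for every compact $K\subset X$.
\item If $X$ is projective, $\phi$ is \emph{admissible} if for every rational $\varepsilon>0$ there is a psh metric on $\KF+\varepsilon A$ over $X$ which is at least $\phi+\varepsilon a$ on $L$.
\end{enumerate}
For $x\in X\setminus\Sigma$, let $\kappa_\F(x)$ be the supremum of $\phi(x)$ over all admissible subsolutions $\phi$ on the leaf through $x$.
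\end{definition}

\begin{remark}\label{blowup}
Let $C$ be a curve of genus two. Blow up a point of $C\times C$ and consider the foliation given by one projection. One leaf is now a punctured copy of $C$. Its Poincar\'e metric is strictly larger than the limit of the metrics on the nearby leaves, so the $\kappa_L$ do not form a psh metric. Brunella corrects this by filling in certain ends of the leaves \cite{Br2}. Admissibility plays the same role here.
\end{remark}

\begin{theorem}\label{main}
Let $\F$ be a foliation of any rank on a projective or Stein manifold $X$. Then $\kappa_\F$ is psh on $X\setminus\Sigma$, and it is an admissible subsolution on every leaf. It extends to a psh metric on $\KF$ over $X$, possibly identically $-\infty$.
\end{theorem}

\begin{proof}
Consider the psh metrics on $\KF$ over $X$ which are subsolutions on every leaf. By \eqref{schwarz} and Lemma \ref{stable} there is a largest one, which we call $\Phi$. Its restrictions to the leaves are admissible, so $\Phi\le\kappa_\F$. It remains to show that $\phi\le\Phi|_L$ for every admissible subsolution $\phi\not\equiv-\infty$ on a leaf $L$.

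Extend $\phi$ by $-\infty$ to $X\setminus\Sigma$, and let $w$ be the upper semicontinuous regularization of this extension. It is a leafwise subsolution, by Lemma \ref{stable} applied to a constant sequence. Let $\varepsilon=1/j$, for a large integer $j$.

Suppose first that $X$ is projective. Take $E=\varepsilon A$ and $\psi=\varepsilon a$. Admissibility for $\varepsilon/2$ and Theorem \ref{approx} give a metric $h$ as in Proposition \ref{key}, with $Z=\Sigma\cup\{h=-\infty\}$, such that $\phi+\psi\le h$ on $L$. Since $h$ is continuous off $Z$, we have $w+\psi\le h$ there. Choose sections $s_i$ of some multiple $dA$ whose common zero set is $Z$, scaled so that
\[
\sigma=\tfrac1d\log\textstyle\sum_i|s_i|^2-a\le0 .
\]
For $0<\eta<\varepsilon$, the metric $\chi=\psi+\eta\sigma$ is smooth and strictly psh off $Z$, and $w+\chi-h\le\eta\sigma$. So Proposition \ref{key} applies. The metric $u_j$ which it provides does not depend on $\eta$, and letting $\eta\to0$ gives $\phi+\psi\le u_j$ on $L\setminus Z$. This also holds on $L\cap Z$, where $\phi=-\infty$.

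Suppose next that $X$ is Stein, with a smooth strictly psh exhaustion function $\rho$. Choose a smooth metric $h_0$ on $\KF$ with $\ddb h_0\ge\ddb\rho$. Let $X_j$ be the component of $\{\rho<j\}$ containing a fixed point. We apply Proposition \ref{key} on the Stein manifold $X_j$, with $E$ trivial, $Z=\Sigma\cap X_j$, and
\[
\psi=\varepsilon\rho,\qquad h=h_0-\log(j-\rho),\qquad\chi=\psi+\eta\log\textstyle\sum_i|s_i|^2 .
\]
Here the $s_i$ are finitely many holomorphic functions on $X$ with common zero set $\Sigma$, scaled so that $\chi\le\psi$ on $X_j$. By admissibility, $w-h_0$ is bounded above on $X_j$. So $w+\chi-h$ tends to $-\infty$ at $\Sigma$ and at $\partial X_j$. Letting $\eta\to0$, we again obtain $u_j$ with $\phi+\psi\le u_j$ on $L\cap X_j$.

In both cases, the local weights of $\psi$ tend to zero as $j\to\infty$. By \eqref{schwarz} and Lemma \ref{stable}, the weights $\ulim u_j$ define a psh metric on $\KF$ which is a subsolution on every leaf. It dominates $\phi$ on $L$, and it is at most $\Phi$.
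\end{proof}

\subsection{Removing the growth condition}

\begin{theorem}\label{auto}
Let $\F$ be a foliation on a projective or Stein manifold $X$.
\begin{enumerate}
\item If $\F$ is regular, then $\kappa_\F|_L=\kappa_L$ for every leaf $L$.
\item Suppose that $X$ is Stein, or that $X$ is projective and $\KF$ is nef. Then $\kappa_\F|_L=\kappa_L$ for almost every leaf, and for every leaf if $T_\F$ is locally free.
\end{enumerate}
\end{theorem}

\begin{proof}
We must show that $\kappa_L$ is admissible. We begin with the second statement. If $\KF$ is nef, then $\KF+\varepsilon A$ has a smooth psh metric. So in both cases it suffices to bound $\kappa_L$ from above on compact subsets of $X$.

Suppose that $T_\F$ has a frame $v_1,\dots,v_p$ near a point of $X$. For $x$ near that point, composing the flows of the $v_i$ gives a map to $X$ from a ball in $\C^p$ of fixed radius. It sends $0$ to $x$, and the coordinate vectors at $0$ to the $v_i(x)$. The flows preserve $T_\F$, and hence $\Sigma$, so for $x\in L$ the image lies in $L$. Applying \eqref{schwarz} to the pullback of $\kappa_L$ bounds its weight at $x$, in the frame dual to $v_1\wedge\dots\wedge v_p$, by a constant independent of $x$.

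Now let $T_\F$ be arbitrary and let $X$ be Stein. Cover $X\setminus\Sigma$ by countably many flow boxes $V_i$, with envelopes $\pi_i:W_i\to\C^q$ as in Proposition \ref{envelope}. Call a leaf \emph{good} if, for every $i$, its plaques in $V_i$ lie over regular values of $\pi_i$. By Sard's theorem, almost every leaf is good. Apply Theorem \ref{main} to the pullback of $\F$ to $W_i$, and restrict the resulting psh metric to $V_i\subset W_i$. Call this restriction $k_i$.

If $t\in T$ is a regular value, then $U_t$ is a leaf in $W_i$ and a closed submanifold. So all subsolutions on it are admissible. It follows that $k_i=\kappa_L$ on $L\cap V_i$ for every good leaf $L$. The psh metrics $k_i$ thus agree almost everywhere on overlaps, and hence everywhere. They glue to a psh metric on $X\setminus\Sigma$, which extends to $X$. This metric is locally bounded above on $X$ and equals $\kappa_L$ on the good leaves, as required. For projective $X$, apply this argument to the complements of finitely many hyperplane sections with empty intersection. This proves the second statement, and the first one for Stein manifolds.

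Finally, let $\F$ be regular, let $X$ be projective, and put $\phi=\kappa_L$. We may assume that $\phi\not\equiv-\infty$. Choose finitely many flow boxes such that the subsets $\{|z|<\frac14\}$ cover $X$. Let $\theta$ be a cutoff function on $B$ which equals $1$ on $\{|z|\le\frac12\}$. Choose an integer $\ell$ such that, on all plaques and for all $|z_0|\le\frac14$, the curvature of $\ell a+p\,\theta\log|z-z_0|^2$ is at least $\ddb a$.

Let $m\geq 0$, and let $x=(z_0,t)\in L$ with $|z_0|<\frac14$ and $\phi(x)>-\infty$. Theorem \ref{ot} gives a function $f$ on the plaque through $x$, with $f(x)=1$ and $\|f\|^2_{m\phi+\ell a}\le Ce^{-(m\phi+\ell a)(x)}$. Apply Theorem \ref{hormander} on $\widetilde L$ to $\theta f$, with the metric $m\phi+\ell a+p\,\theta\log|z-z_0|^2$. We obtain a holomorphic section on $\widetilde L$ with the same value at $x$ and the same bound, up to a constant independent of $x$. Since $\phi$ is bounded above by \eqref{schwarz}, this shows that
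\[
b(m\phi+\ell a)\ge(m+1)\phi+\ell a-C\qquad\text{on }L.
\]
Define $h_0=\ell a$ and $h_{m+1}=b(h_m)$. By Theorem \ref{bergman}, $h_m$ is a psh metric on $m\KF+\ell A$ over $X$. By induction, $h_m\ge m\phi+\ell a-C_m$ on $L$. Given $\varepsilon$, choose $m>\ell/\varepsilon$. Then $(h_m+C_m)/m+(\varepsilon-\ell/m)a$ is a psh metric on $\KF+\varepsilon A$ which dominates $\phi+\varepsilon a$ on $L$.
\end{proof}

We end with two consequences. The first extends the theorem of Schumacher and Tsuji from fibrations to foliations.

\begin{corollary}
Let $\F$ be a regular foliation on a projective or Stein manifold. If every leaf has a complete K\"ahler metric with $\operatorname{Ric}(g)=-g$, then the volume forms of these metrics define a psh metric on $\KF$. This applies in particular when $X$ is projective and $\KF$ has a smooth metric whose curvature is positive along the leaves.
\end{corollary}

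\begin{proof}
Combine Theorems \ref{main} and \ref{auto} with Lemma \ref{complete}. In the last case, the curvature restricts to a complete K\"ahler metric of bounded geometry on each leaf, with Ricci potential bounded together with all its derivatives. The complete K\"ahler--Einstein metrics then exist by the theorem of Cheng and Yau \cite{CY}.
\end{proof}

The second extends Brunella's result that parabolic leaves are exceptional as soon as one leaf is hyperbolic.

\begin{corollary}
Let $\F$ be a regular foliation of rank $p$ on a projective or Stein manifold. Suppose that one leaf is covered by a bounded domain in $\C^p$, or is compact and of general type. Then the union of the leaves which receive a holomorphic map of generic rank $p$ from $\C^p$ is locally pluripolar.
\end{corollary}

\begin{proof}
The given leaf has $\kappa_L\not\equiv-\infty$. For a bounded domain, restrict the K\"ahler--Einstein volume form of a ball containing it. For a leaf of general type, write $mK_L=A'+\operatorname{div}(s)$, where $A'$ has a smooth metric $a'$ of positive curvature. Then $(a'+\log|s|^2)/m-C$ is a subsolution for large $C$. Hence $\kappa_\F$ is a psh metric which is not identically $-\infty$.

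On the other hand, applying \eqref{schwarz} to large balls shows that $-\infty$ is the only subsolution on $\C^p$. So $\kappa_\F=-\infty$ on all of the leaves in question.
\end{proof}

\end{document}
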